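\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{Knotted Lagrangian Tori and the Thomas--Yau Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction and main results} \label{S:intro}

This note is about whether a Lagrangian submanifold with standard
invariants must itself be standard. Buhovsky~\cite{Bu} proved that a
Lagrangian $L\subset T^*S^{2k+1}$ with $H_1(L,\Z)=0$ has the mod $2$
cohomology of a sphere. He offered this as evidence for the nearby
Lagrangian conjecture, by which a closed exact Lagrangian in $T^*Q$
should be isotopic to the zero-section. Such a Lagrangian is now known
to be simple homotopy equivalent to $Q$~\cite{AK}, and the conjecture
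holds for some surfaces (see e.g.~\cite{DGI,GWY}). Its Hamiltonian form
was recently disproved~\cite{O} for $Q=S^9\times S^{N-1}$, with $N$
large and not explicit.

We consider the closed counterpart of $T^*T^n$, a symplectic torus
$X=\R^{2n}/\Gamma$ with a constant form $\omega$. We show that there
uniqueness fails infinitely often, in every dimension $2n\geq12$.
Lagrangian submanifolds are closed and connected, and a
\emph{Lagrangian isotopy} is a smooth path of embedded ones, with no
condition on its flux. A linear Lagrangian torus $L_0\subset X$
determines a covering $T^*L_0\to X$. We impose on $L_0$ the condition
\begin{equation}\tag{$*$}
 \omega(e,\gamma)=0\quad\text{for some } 0\neq e\in\pi_1(L_0)
 \text{ and some }\gamma\in\Gamma\setminus\pi_1(L_0).
\end{equation}
For $n\geq 2$ this is automatic when $\omega$ has rational periods. In
particular it holds for every linear Lagrangian torus in the standard
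$\R^{2n}/\Z^{2n}$.

\begin{thm} \label{T:knots}
 Let $n\geq6$ and let $L_0\subset X$ be a linear Lagrangian torus
 satisfying $(*)$. There are Lagrangian tori $L_1,L_2,\ldots\subset X$
 such that:
 \begin{enumerate}
 \item no two of $L_0,L_1,L_2,\ldots$ are Lagrangian isotopic;
 \item for $j\geq1$, no symplectomorphism of $X$ takes a linear torus
 to $L_j$;
 \item each $L_j$ is smoothly isotopic to $L_0$, and has a lift to
 $T^*L_0$ which is Hamiltonian isotopic to the zero-section.
 \end{enumerate}
\end{thm}

The familiar examples of knotted Lagrangians, such as those
of~\cite{Che,Se,V}, are recognized by Floer homology or by holomorphic
discs. Our tori bound no discs of non-zero area, and their Floer
homology can be computed in the covering $T^*L_0$, where by (3) they are
standard. Abouzaid and Smith~\cite{AS} showed that Floer cohomology
cannot tell a Lagrangian torus of Maslov class zero in $T^4$ from a
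linear one. Theorem~\ref{T:knots} shows that in higher dimensions such
information does not determine the isotopy class.

The same thing happens for exact Lagrangians. Let $S$ be the Liouville
completion of a two-torus with an open disc removed.

\begin{thm} \label{T:exact}
 For $n\geq6$ the Liouville manifold $T^*T^{n-1}\times S$ contains
 infinitely many exact Lagrangian tori which are smoothly isotopic and
 pairwise not Lagrangian isotopic.
\end{thm}

Our last result concerns special Lagrangians. Let $\Omega$ be the
holomorphic volume form of a Calabi--Yau manifold. An oriented
Lagrangian $L$ is \emph{special} if $\Omega|_L$ has constant phase, and
\emph{almost calibrated} if $\operatorname{Re}\Omega|_L>0$. In the almost
calibrated setting, the conjecture of Thomas and Yau~\cite{Th,TY} says
that a stable $L$ is Hamiltonian isotopic to a special Lagrangian. Here
\emph{stable} means that $L$ is not Hamiltonian isotopic to a Lagrangian
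connected sum of two almost calibrated Lagrangians whose phases come in
the destabilizing order.

\begin{thm} \label{T:TY}
 For every $n\geq6$ and $\delta>0$ there is a flat K\"ahler torus of
 complex dimension $n$ which contains infinitely many pairwise
 non-isotopic Lagrangian tori $L$ with the following properties:
 \begin{enumerate}
 \item the phase of $L$ lies in $(-\delta,\delta)$;
 \item the homology class of $L$ is not a sum of the classes of two
 almost calibrated Lagrangians, so $L$ is stable;
 \item $L$ is not Lagrangian isotopic to any special Lagrangian.
 \end{enumerate}
\end{thm}

So the Thomas--Yau conjecture, with Hamiltonian isotopy understood in
its usual sense, is false even for stable Lagrangians of nearly constant
phase. Compare Neves~\cite{N}, who found singularities of mean curvature
flow starting from Lagrangians that are not almost calibrated.

We should say what these theorems do not give. Our tori become standard
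if self-intersections are allowed during the deformation. They therefore
do not contradict Joyce's reformulation~\cite{J} of the Thomas--Yau
conjecture; they show that its use of immersed Lagrangians cannot be
avoided. They are also standard in $T^*T^n$, so they give no new
counterexample to the nearby Lagrangian conjecture. We have no result
for $n\leq5$.

The idea of obstructing Lagrangian isotopies by combining generating
functions with stable pseudo-isotopy theory is due to Eliashberg and
Gromov~\cite{EG}. Proposition~\ref{P:links} below is a version of their
argument for closed $1$-forms. That non-vanishing closed $1$-forms on
$T^n$ in one cohomology class need not be isotopic is also known;
see Sikorav~\cite{Si1}. The new step is to apply these ideas to the link
formed by a lift of a connected Lagrangian and one of its deck
translates, and to build connected Lagrangians for which this link is
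non-trivial.

Section~\ref{S:tools} sets up the obstruction. The tori are constructed,
and the three theorems proved, in Section~\ref{S:proofs}.

\section{Generating functions and pseudo-isotopies} \label{S:tools}

We begin by recalling what we need from pseudo-isotopy theory. For a
compact connected manifold $P$, let $\E(P)$ be the space of functions
$y:P\times[-1,1]\to\R$ which have no critical points and agree with the
coordinate $t\in[-1,1]$ near the boundary. By Cerf~\cite{Ce} this is a
model for the space of pseudo-isotopies of $P$. The set $\pi_0\E(P)$ is
a group under stacking of intervals. Choose a vector field $V$ with
$dy(V)=1$ and $V=\partial_t$ near the boundary. Its flow from the bottom
to the top is a diffeomorphism of $P$, and this defines a homomorphism
\[
 \mu:\pi_0\E(P)\to\pi_0\operatorname{Diff}(P).
\]

Let $q$ be a non-degenerate quadratic form on $\R^M$. Fix a compactly
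supported function $\chi:\R^M\to[0,1]$ equal to $1$ on the unit ball,
and extend $y-t$ by zero to $P\times\R$. For large $R$ the function
\begin{equation} \label{E:susp}
 t+q(\xi)+\chi(\xi/R)\,(y-t)
\end{equation}
on $P\times\R^M\times\R$ has no critical points. If we take
$\tau=t+q(\xi)$ as the last coordinate, it equals $\tau$ for large
$|\xi|$, for large $|\tau|$, and near $\partial P$. After rescaling it
is an element of $\E(P\times D^M)$, the \emph{suspension} of $y$.

For a free abelian group $\pi$ put $W(\pi)=\Z_2[\pi]/\Z_2\cdot1$. Call
an element of $W(\pi)$ \emph{symmetric} if it is fixed by the involution
$g\mapsto g^{-1}$. Suppose that $P$ is aspherical, $\dim P\geq5$, and
$\pi=\pi_1(P)$ is free abelian. We use three facts.
\begin{enumerate}
\item[(A)] The second Hatcher--Wagoner invariant is a surjective
homomorphism $\Theta:\pi_0\E(P)\to W(\pi)$~\cite{HW}. (It is defined on
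the whole group because $\operatorname{Wh}_2(\pi)=0$. Since
$\pi_2(P)=0$, the correction found in~\cite{I} plays no role.)
\item[(B)] $\Theta$ is natural for codimension zero embeddings, in
particular for diffeomorphisms, and is unchanged by
suspension~\cite{HW,H}.
\item[(C)] If $P=T^d$ with $d\geq6$ and $\mu(y)=1$, then $\Theta(y)$ is
symmetric. This is part of the computation of
$\pi_0\operatorname{Diff}(T^d)$ by Hatcher~\cite[Theorem~4.1]{H} and
Hsiang--Sharpe~\cite{HS}.
\end{enumerate}

We also use the existence theorem for generating
functions~\cite{Cha,LS,Si2}, in its form with a parameter
(see~\cite{The}). Write $T^n=\R^n/\Z^n$.
\begin{enumerate}
\item[(D)] Let $K_s$, $s\in[0,1]$, be the images of the zero-section
under a Hamiltonian isotopy of $T^*T^n$. There are a non-degenerate
quadratic form $q$ on some $\R^N$ and a smooth family of functions
$F_s(x,\xi)$ on $T^n\times\R^N$, with $dF_s-dq$ uniformly bounded, such
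that
\[
 K_s=\{(x,\partial_xF_s)\,:\,\partial_\xi F_s=0\}.
\]
\end{enumerate}

Fix a constant $1$-form $k\neq0$ on $T^n$. Let $\theta_0,\theta_1$ be
nowhere vanishing closed $1$-forms cohomologous to $k$. We call them
\emph{stably isotopic} if, for some non-degenerate quadratic form $q$ on
some $\R^M$, the forms $\theta_0+dq$ and $\theta_1+dq$ are joined by a
path of nowhere vanishing forms
\begin{equation} \label{E:path}
 \eta_s=k+dq+dG_s\quad\text{on }T^n\times\R^M,
 \qquad dG_s\text{ uniformly bounded}.
\end{equation}
We may always add variables to $q$, so this is an equivalence relation.

If a Lagrangian in $T^*T^n$ is isotopic to a graph, its projection to
$T^n$ is a homotopy equivalence. The restriction of $p\,dx$ then defines
a class in $H^1(T^n,\R)$, its \emph{Liouville class}. We identify such
classes with constant forms.

\begin{prop} \label{P:links}
 Let $A_s,B_s$, $s\in[0,1]$, be Lagrangian isotopies in $T^*T^n$ with
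 $A_s\cap B_s=\emptyset$. Suppose that for $i=0,1$ the submanifolds
 $A_i,B_i$ are graphs of closed forms $\alpha_i,\beta_i$. Suppose also
 that the Liouville class of $A_s$ minus that of $B_s$ is $c(s)k$, with
 $c(s)>0$. Then $(\alpha_0-\beta_0)/c(0)$ and $(\alpha_1-\beta_1)/c(1)$
 are stably isotopic.
\end{prop}

\begin{proof}
 Dividing the cotangent coordinate by $c(s)$, we may assume $c=1$.
 Translate $A_s$ and $B_s$ fibrewise by minus their Liouville classes.
 We get two isotopies of exact Lagrangians, which are therefore
 Hamiltonian, and each starts at the graph of an exact form. By (D) they
 have generating functions $F_s(x,\xi)$ and $F'_s(x,\xi')$, with
 quadratic parts $q_1(\xi)$ and $q_2(\xi')$. A zero of
 \[
  \eta_s=k+dF_s-dF'_s
 \]
 would give a point of $A_s\cap B_s$. So $\eta_s$ is a path as
 in~\eqref{E:path}, with $q=q_1-q_2$.

 It remains to correct the two ends. Fix $i\in\{0,1\}$ and put
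 $\theta=\alpha_i-\beta_i$. Subtract from $F_i$ and $F'_i$ primitives of
 the exact forms whose graphs they generate. This gives
 $\eta_i=\theta+dH-dH'$, where $H$ and $H'$ generate the zero-section.
 For $0<\lambda\leq1$ the function
 $H_\lambda(x,\xi)=\lambda^2H(x,\xi/\lambda)$ also generates the
 zero-section, and $|dH_\lambda-dq_1|\leq C\lambda$. The same holds for
 $H'_\lambda$ and $q_2$. Hence the forms
 $\theta+dH_\lambda-dH'_\lambda$ vanish nowhere, and they tend uniformly
 to $\theta+dq$ as $\lambda\to0$. Since
 $|\theta+dq|\geq\min|\theta|>0$, for small $\lambda$ a linear homotopy
 completes the path.
\end{proof}

Next we turn pseudo-isotopies into closed forms. From now on $n\geq6$
and $P=S^1\times D^{n-2}$, where $S^1=\R/\Z$. Suppose that $k(e)=0$ for
a primitive vector $e\in\Z^n$. Linear coordinates
$(\varphi,z,t)\in S^1\times\R^{n-2}\times\R$ on $\R^n/\Z e$ are called
\emph{adapted} if $\partial_\varphi=e$ and $dt=k$. For small $r>0$ the
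box
\[
 U_r=\{|z|\leq r,\ |t|\leq r\}
\]
embeds in $T^n$. Given $y\in\E(P)$, put
\[
 g_y(\varphi,z,t)=r\,y(\varphi,z/r,t/r)-t\quad\text{on }U_r,
 \qquad g_y=0\quad\text{elsewhere},
\]
and let $\theta_y=k+dg_y$. This closed form vanishes nowhere. Decreasing
$r$, or deforming the adapted coordinates, changes $\theta_y$ by a path
of nowhere vanishing forms in the class $k$.

\begin{prop} \label{P:invariant}
 If $\theta_y$ and $\theta_{y'}$ are stably isotopic, then
 $\Theta(y)-\Theta(y')$ is symmetric.
\end{prop}

\begin{proof}
 Take a path~\eqref{E:path} with $M\geq2$, $G_0=g_y$ and $G_1=g_{y'}$.
 We will make the forms $\eta_s$ into fibrations over the circle and
 compare the monodromies at the two ends.

 \emph{Making $k$ integral.} Since $|dq|\to\infty$ at infinity,
 $|\eta_s|$ has a positive lower bound. Choose a rational constant form
 $k'$ close to $k$ with $k'(e)=0$, and coordinates adapted to $k'$ close
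 to the given ones. The resulting functions $g_y,g_{y'}$ are $C^1$-close
 to the old ones. Replacing $k$ by $k'$ in $\eta_s$, and adding a short
 linear segment at each end, we get a stable isotopy for $k'$. After
 multiplying by a positive constant we may therefore assume that $k$ is
 integral and primitive.

 Choose $v\in\Z^n$ with $k(v)=1$. Then $T^n=F\times S^1$, where $F$ is
 the $(n-1)$-torus tangent to $\ker k$ and the circle is spanned by $v$.
 Subtracting multiples of $t$ from $\varphi$ and $z$ deforms the adapted
 coordinates to ones with $\partial_t=v$.

 \emph{Making the support compact.} We have $|G_s|\leq C(1+|\xi|)$. So
 the differential of $\chi(\xi/R_1)G_s$ is bounded independently of $s$
 and of $R_1\geq1$. For large $R_1$ it is smaller than $|dq|$ wherever
 $|\xi|\geq R_1$. Replacing $G_s$ by $\chi(\xi/R_1)G_s$ therefore
 creates no zeros of $\eta_s$.

 Write $R_1=R\sqrt r$. Then $G_0=\chi(\xi/(R\sqrt r))\,g_y$. On
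 $U_r\times\R^M$, the function $t+q+G_0$ is $r$ times the
 suspension~\eqref{E:susp}, evaluated at
 $(\varphi,z/r,t/r,\xi/\sqrt r)$. We can now decrease $r$ with $R$
 fixed, without creating zeros, and do the same for $G_1$. Put
 $\tau=t+q(\xi)\in\R/\Z$. Once $r$ is small, both $G_0$ and $G_1$ are
 supported in $\{|\tau|<1/8\}$ and are less than $1/8$ in absolute
 value.

 \emph{Monodromy.} The maps
 \[
  h_s=\tau+G_s:\ T^n\times\R^M\to\R/\Z
 \]
 are submersions which equal $\tau$ outside a fixed compact set. Choose
 compactly supported vector fields $Z_s$ with
 $dh_s(Z_s)=-\partial_sG_s$. Their flow gives a compactly supported
 diffeomorphism $\psi$ with $h_1\circ\psi=h_0$. The maps $h_0$ and $h_1$
 have the same fibre over $1/2$, namely
 \[
  N=\{\tau=1/2\}\cong F\times\R^M,
 \]
 and so $\psi$ preserves $N$.

 For $i=0,1$ choose a vector field $V_i$ with $dh_i(V_i)=1$ which equals
 $v$ outside a compact set. The flow of $v$ is $1$-periodic, so the
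 time-one map of $V_i$ restricts to a compactly supported diffeomorphism
 $m_i$ of $N$. The possible $V_i$ form a convex set, so the compactly
 supported isotopy class of $m_i$ is well defined. Since $\psi_*V_0$ is
 a possible choice of $V_1$, the maps $m_1$ and $\psi m_0\psi^{-1}$ are
 isotopic with compact support.

 Embed a large ball of $\R^M$ in $T^M$, and extend all these maps by the
 identity to $T^d=F\times T^M$, where $d=n-1+M$. Cutting along $N$ turns
 $h_0$ and $h_1$ into elements $Y_0,Y_1\in\E(T^d)$ with
 $\mu(Y_i)=[m_i]$. They are the suspensions of $y$ and $y'$, extended
 along an embedding $P\times D^M\to T^d$ which sends the generator of
 $\pi_1(P)$ to $e$. We have shown that
 $\mu(Y_1)=\mu(\psi_*Y_0)$.

 The extension of $\psi$ acts trivially on $\pi_1(T^d)$, because this
 group is generated by loops outside its support. By (B),
 $\Theta(\psi_*Y_0)=\Theta(Y_0)$, and so by (C) the element
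 $\Theta(Y_0)-\Theta(Y_1)$ is symmetric. By (B) again, it is the image
 of $\Theta(y)-\Theta(y')$ under the map $W(\Z)\to W(\Z^d)$ induced by
 $1\mapsto e$. This map is injective and commutes with the involutions,
 which proves the proposition.
\end{proof}

\section{Proofs of theorems} \label{S:proofs}

\begin{proof}[Proof of Theorem~\ref{T:knots}]
 The plan is as follows. The tori will be images of graphs of exact
 forms under the covering $T^*T^n\to X$. Such a graph projects to an
 embedded torus exactly when it misses its deck translates, that is,
 when certain closed $1$-forms have no zeros. We first push the graph
 very close to one translate, along a neighbourhood of a circle. In the
 narrow gap between the two sheets we then insert a pseudo-isotopy $y$.
 The closed form belonging to this translate becomes equivalent to
 $\theta_y$, and Section~\ref{S:tools} shows that no Lagrangian isotopy
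 in $X$ can remove $y$.

 \emph{Step 1: coordinates.} Choose affine symplectic coordinates
 $(x,p)$ in which $L_0=\{p=0\}$ and $\pi_1(L_0)=\Z^n\times0$. The deck
 transformations of $T^*T^n\to X$ are translations by vectors
 $\gamma'=(a',k')\in\Gamma$. Their components $k'$ form a lattice
 $\Lambda$ of constant $1$-forms, and $k'$ determines the deck
 transformation.

 By $(*)$ there are a primitive $e\in\Z^n$ and an element
 $\gamma=(a,k)\in\Gamma$, with $k$ primitive in $\Lambda$, such that
 $k(e)=0$. For a symmetric matrix $B$, the shear
 $(x,p)\mapsto(x+Bp,p)$ is symplectic and replaces $a$ by $a+Bk$. So we
 may assume that
 \begin{equation} \label{E:a}
  a\notin\R e+\Z^n.
 \end{equation}
 Fix adapted coordinates $(\varphi,z,t)$. By the \emph{$t$-component} of
 a covector we mean its value on $\partial_t$.

 The graph of a $1$-form $\beta$ meets its translate by $(a',k')$ if and
 only if the form
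 \begin{equation} \label{E:diff}
  k'+\beta(x)-\beta(x+a')
 \end{equation}
 has a zero. So the graph projects to an embedded torus in $X$ if these
 forms have no zeros for $k'\neq0$.

 \emph{Step 2: the pseudo-isotopies.} For $y\in\E(P)$, the Gauss map
 $dy/|dy|$ sends $P\times[-1,1]$ to $S^{n-1}$ and is constant near the
 boundary. Its homotopy class defines a homomorphism from $\pi_0\E(P)$
 to the finitely generated abelian group
 $\pi_{n-1}(S^{n-1})\oplus\pi_n(S^{n-1})$. Let $K$ be its kernel.

 By (A), the group $W(\Z)/\Theta(K)$ is a quotient of $\pi_0\E(P)/K$. It
 is finitely generated and of exponent at most two, hence finite. On the
 other hand, the symmetric elements have infinite index in $W(\Z)$. We
 can therefore choose $y_0=t,\,y_1,\,y_2,\ldots$ representing elements
 of $K$ such that
 \begin{equation} \label{E:distinct}
  \Theta(y_i)-\Theta(y_j)\quad\text{is not symmetric for }i\neq j.
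 \end{equation}
 Each $dy_j$ is homotopic to $dt$ through nowhere vanishing $1$-forms
 which equal $dt$ near the boundary.

 \emph{Step 3: the construction.} Consider the segment
 \[
  J=\{\sigma k:\ -1\leq\sigma\leq1/4\}.
 \]
 Since $k$ is primitive, $J\cap\Lambda=\{0,-k\}$. Choose a bounded
 convex open neighbourhood $J'$ of $J$ such that
 $J'\cap\Lambda=\{0,-k\}$ and all covectors in $J'$ have $t$-component
 in $(-5/4,1/2)$. Only finitely many deck transformations $(a',k')$ have
 $k'\in J'-J'$; call these \emph{relevant}. Note that $\gamma$ is
 relevant. Choose $r_0$ so small that $U_{r_0}$ embeds in $T^n$ and
 misses its translate by $a'$, for every relevant $(a',k')$ with
 $a'\notin\R e+\Z^n$.

 Let $b:\R^{n-2}\to[0,1]$ be supported in the open unit ball and equal
 to $1$ near $0$. Let $\rho:\R\to\R$ be supported in $(-1,1)$, with
 $\rho(t)=t$ near $0$ and $-1/4\leq\rho'\leq1$. For $r_1<r_0$ define
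 \[
  u(\varphi,z,t)=-\,b(z/r_0)\,r_1\,\rho(t/r_1),
 \]
 extended by zero to $T^n$. The $t$-component of $du$ lies in
 $[-1,1/4]$, and its other components are $O(r_1/r_0)$. Fix $r_1$ so
 small that $du$ takes values in $J'$. Then fix $r$ so small that
 $u=-t$ on $U_r$. These choices do not depend on $j$.

 Let $\alpha$ be a nowhere vanishing $1$-form on $P\times[-1,1]$, not
 necessarily closed, which equals $dt$ near the boundary. Let $\alpha_r$
 be $r$ times its pull-back under
 $(\varphi,z,t)\mapsto(\varphi,z/r,t/r)$, extended by $k$ outside $U_r$.
 For $0<\eps<1$ put
 \[
  \beta=(1-\eps)\,du+\eps\,(\alpha_r-k).
 \]
 We claim that for small $\eps$, uniformly for $\alpha$ in a compact
 family, the graph of $\beta$ projects to an embedded torus in $X$.

 Outside $U_r$ we have $\beta=(1-\eps)du$, which lies in $J'$ and has
 $t$-component greater than $-1$. On $U_r$ we have
 $\beta=-k+\eps\alpha_r$. So for small $\eps$ the form $\beta$ takes
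 values in $J'$ and never equals $-k$. In particular it never takes a
 value in $\Lambda\setminus\{0\}$. Now let $(a',k')$ be a deck
 transformation with $k'\neq0$. There are three cases.
 \begin{itemize}
 \item If it is not relevant, then~\eqref{E:diff} has no zeros, by the
 definition of relevance.
 \item If it is relevant and $a'\in\R e+\Z^n$, then $u$ is invariant
 under translation by $a'$. So~\eqref{E:diff} equals $k'+O(\eps)$ and
 has no zeros for small $\eps$.
 \item If it is relevant and $a'\notin\R e+\Z^n$, then at each point at
 least one of $\beta(x)$ and $\beta(x+a')$ vanishes. A zero
 of~\eqref{E:diff} would force $\beta$ to take the value $\pm k'$, which
 is impossible.
 \end{itemize}
 This proves the claim. The same argument applies to the forms
 $\sigma\,du$ with $0\leq\sigma<1$.

 For $j\geq1$, take $\alpha=dy_j$ and a sufficiently small $\eps_j$.
 Then $\beta=df_j$, where
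 \begin{equation} \label{E:f}
  f_j=(1-\eps_j)\,u+\eps_j\,g_{y_j}.
 \end{equation}
 Put $f_0=0$. Let $\wt L_j$ be the graph of $df_j$ and let $L_j$ be its
 image in $X$. It is an embedded Lagrangian torus, and $\wt L_j$ is
 Hamiltonian isotopic to the zero-section. We choose $\eps_j$ so that
 the claim applies to the whole homotopy from $dy_j$ to $dt$ found in
 Step~2. This homotopy, followed by the forms $\sigma\,du$, gives a
 smooth isotopy from $L_j$ to $L_0$. Thus (3) holds.

 \emph{Step 4: the link with the translate.} Up to a translation of
 $T^n$, the difference of the forms whose graphs are $\wt L_j+\gamma$
 and $\wt L_j$ is
 \[
  \zeta_j=k+df_j(x)-df_j(x+a).
 \]
 We show that $\zeta_j$ is joined to $\theta_{y_j}$ by nowhere vanishing
 forms in the class $k$. For $j=0$ the two forms are equal, so let
 $j\geq1$.

 By~\eqref{E:a}, the last two terms of $\zeta_j$ have disjoint supports.
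 The $t$-component of $df_j$ is less than $1/2$, so the last term can be
 scaled to zero without creating zeros. This leaves $k+df_j$, which is
 the form $\sigma=1-\eps_j$ in the family
 \[
  k+\sigma\,du+(1-\sigma)\,dg_{y_j},\qquad 0\leq\sigma\leq1-\eps_j.
 \]
 On $U_r$ such a form equals $(1-\sigma)\theta_{y_j}$. Outside $U_r$ its
 $t$-component is at least $1-\sigma$. So it has no zeros, and at
 $\sigma=0$ it is $\theta_{y_j}$.

 \emph{Step 5: proof of (1).} Suppose there is a Lagrangian isotopy in
 $X$ from $L_i$ to $L_j$. Lift it to an isotopy $B_s$ in $T^*T^n$
 starting at $\wt L_i$. It ends at a deck translate of $\wt L_j$. Put
 $A_s=B_s+\gamma$. The isotopy in $X$ is embedded, so
 $A_s\cap B_s=\emptyset$. The Liouville classes of $A_s$ and $B_s$
 differ by $k$.

 By Proposition~\ref{P:links}, a translate of $\zeta_i$ is stably
 isotopic to a translate of $\zeta_j$. Translations are isotopic to the
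 identity, so by Step~4 the forms $\theta_{y_i}$ and $\theta_{y_j}$ are
 stably isotopic. Proposition~\ref{P:invariant} and~\eqref{E:distinct}
 give $i=j$.

 \emph{Step 6: proof of (2).} Suppose that a symplectomorphism $\Phi$
 takes a linear torus $L'$ to $L_j$. Lift it to a symplectomorphism
 \[
  \wt\Phi:\R^{2n}/\pi_1(L')\to T^*T^n
 \]
 which takes a lift $\wt L'$ of $L'$ to $\wt L_j$. There is a vector
 $\gamma'\in\Gamma$, not tangent to $L'$, such that
 $\wt\Phi(\,\cdot+\gamma')=\wt\Phi(\cdot)+\gamma$. The Lagrangians
 \[
  A_s=\wt\Phi(\wt L'+s\gamma')
 \]
 are disjoint from $\wt L_j$ for $s\neq0$. Their flux is linear in $s$,
 and their Liouville classes at $s=0$ and $s=1$ are $0$ and $k$. Hence
 $A_s$ has Liouville class $sk$. Moreover $A_1=\wt L_j+\gamma$ and
 $A_2=\wt L_j+2\gamma$.

 Apply Proposition~\ref{P:links} on the interval $1\leq s\leq2$, with
 $B_s=\wt L_j$. It shows that $\zeta_j$ is stably isotopic to
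 \[
  k+\tfrac12\bigl(df_j(x)-df_j(x+2a)\bigr).
 \]
 The $t$-component of this form exceeds
 $1-\frac12(\frac54+\frac12)>0$, so a linear homotopy joins it to
 $k=\theta_{y_0}$. As in Step~5 we conclude that $j=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:exact}]
 Run the construction for the standard torus, sheared in its last
 factor, with
 \[
  e=e_1,\qquad k=dx_n,\qquad a=e_n/2,\qquad
  (\varphi,z,t)=(x_1,\ldots,x_n),
 \]
 and with $r_1<1/8$. The quotient of $T^*T^n$ by $\gamma$ alone is
 $X'=T^*T^{n-1}\times T^2$, where $T^2$ is the $(x_n,p_n)$-plane modulo
 the vectors $(1,0)$ and $(1/2,1)$. The graphs $\wt L_j$ embed in $X'$.
 Step~5 used only the translate by $\gamma$, so it shows that they are
 pairwise not Lagrangian isotopic in $X'$.

 On all the graphs used in Step~3, and on the graphs of $\sigma\,df_j$
 for $0\leq\sigma\leq1$, we have $p_n=0$ or $|x_n|\leq r_1$. Their
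 projections to $T^2$ therefore miss a small open disc $D$ around
 $(1/4,1/2)$. Make $T^2\setminus D$ a Liouville domain in such a way
 that the circle $\{p_n=0\}$ is exact, and let $S$ be its completion.
 Our tori lie in $X''=T^*T^{n-1}\times(T^2\setminus D)$ and are smoothly
 isotopic there. They are exact, because the graphs of $\sigma\,df_j$
 form an exact regular homotopy in $X''$ starting from an exact torus.

 The negative Liouville flow of $T^*T^{n-1}\times S$ takes Lagrangians
 to Lagrangians, maps $X''$ into itself, and eventually moves any
 compact set into $X''$. So if two of our tori were Lagrangian isotopic
 in $T^*T^{n-1}\times S$, they would be so in $X''\subset X'$, which is
 impossible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:TY}]
 Let $\Gamma$ be generated by the vectors $e_i=(e_i,0)$ and
 $\gamma_j=(a_j,k_j)$, for $1\leq i,j\leq n$. With
 $\omega=\sum dx_i\wedge dp_i$, the periods are
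 \[
  \omega(e_i,e_j)=0,\qquad \omega(e_i,\gamma_j)=k_j(e_i),\qquad
  \omega(\gamma_i,\gamma_j)=k_j(a_i)-k_i(a_j).
 \]
 Choose a basis $k_1,\ldots,k_n$ with $k_n(e_1)=0$, and then vectors
 $a_j$, so that the numbers $\omega(e_i,\gamma_j)$ for $(i,j)\neq(1,n)$
 and $\omega(\gamma_i,\gamma_j)$ for $i<j$ are linearly independent over
 $\mathbb Q$. A generic choice has this property. The torus
 $L_0=\{p=0\}$ satisfies $(*)$, so Theorem~\ref{T:knots} gives tori
 $L_j$, $j\geq1$. We work in the coordinates of Step~1; the shear made
 there does not change the periods.

 For $\lambda>0$ use the complex coordinates
 $w_i=\lambda^{1/2}x_i+\sqrt{-1}\,\lambda^{-1/2}p_i$, the corresponding
 flat K\"ahler metric, and $\Omega=dw_1\wedge\cdots\wedge dw_n$. On
 $L_j$ we have
 \[
  \Omega=\lambda^{n/2}\det\bigl(I+\sqrt{-1}\,\lambda^{-1}
  \operatorname{Hess}f_j\bigr)\,dx_1\wedge\cdots\wedge dx_n .
 \]
 So the phase is at most
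 $n\lambda^{-1}\|\operatorname{Hess}f_j\|$ in absolute value.
 In~\eqref{E:f} the function $u$ does not depend on $j$, and $\eps_j$
 may be taken as small as we like. We can therefore bound these Hessians
 uniformly in $j$, and (1) holds for large $\lambda$.

 For (2), let $c\in H_n(X,\Z)=\bigwedge^n\Gamma$ be the class of an
 oriented Lagrangian. The contraction of $c$ with $\omega$ vanishes.
 Write $e^i,\gamma^j$ for the dual basis. By the independence of the
 periods, the contractions of $c$ with each $\gamma^i\wedge\gamma^j$,
 and with each $e^i\wedge\gamma^j$ for $(i,j)\neq(1,n)$, vanish
 separately. So no basis monomial occurring in $c$ contains two of the
 $\gamma_j$. A monomial with exactly one $\gamma_j$ contains at least
 two of the $e_i$, so it cannot occur either. Hence $c$ is an integer
 multiple of $e_1\wedge\cdots\wedge e_n=[L_0]$. For an almost calibrated
 Lagrangian this multiple is positive, since
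 $\int\operatorname{Re}\Omega>0$. The class $[L_j]=[L_0]$ is not a sum
 of two positive multiples of $[L_0]$, which proves (2).

 Finally, suppose that $L_j$ is Lagrangian isotopic to a special
 Lagrangian $L'$, oriented so that $[L']=[L_0]$. Put
 $\nu=\lambda^{n/2}dx_1\wedge\cdots\wedge dx_n$. Then
 \[
  \operatorname{vol}(L')=\Bigl|\int_{L'}\Omega\Bigr|
  =\Bigl|\int_{L_0}\Omega\Bigr|=\int_{L_0}\nu=\int_{L'}\nu .
 \]
 On any oriented $n$-plane $\nu$ is at most the volume form, with
 equality only on the plane $\{dp=0\}$. Hence $p$ is locally constant on
 $L'$, and $L'$ is a translate of $L_0$. Then $L_j$ is Lagrangian
 isotopic to $L_0$, contrary to Theorem~\ref{T:knots}. This proves (3).
\end{proof}

\end{document}
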